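\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Res}{\mathop{\rm Res}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{{\mathbb E}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\stat}[1]{\medskip\noindent{\emph{#1:}}}
\newcommand{\fin}{\hfill$\bullet$\medskip}

\title{Topological expansion of Hurwitz numbers with any number of prescribed ramification profiles: a residue formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute, in every genus, the generating function of coverings of the sphere ramified over $r$ points, with an independent weight for each cycle length over each point. It is given by the topological recursion on a curve with $r$ components, which we determine. The case $r=3$ contains the model of dually weighted graphs, to all orders in the topological expansion. For rational weights, the generating function of each genus satisfies an algebraic differential equation whose order is bounded independently of the genus.
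\end{abstract}

\section{Introduction}

This article applies the residue method that Eynard and Orantin devised for the 2-matrix model \cite{EO05} to another problem: counting, in every genus, the coverings of the sphere with arbitrarily many prescribed ramification profiles. The method, which originates in \cite{Ey04}, has two steps. A correlation function is written by the Cauchy formula, and a bilinear identity moves the contour to the branch points of a curve. There, the loop equations replace it by products of simpler functions, and their unknown terms drop out because they are regular.

\smallskip

The resulting topological recursion \cite{CEO,EO07} is known to govern simple Hurwitz numbers \cite{BM,EMS} and weighted double Hurwitz numbers \cite{ACEH,BDKS,BCCG}. In all these results, as in the 2-matrix model itself, the cycle lengths are recorded over at most two points. This is the range in which the partition function is a hypergeometric tau function of the Toda hierarchy.

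Recording them over three points amounts to counting hypermaps by the degrees of their vertices, hyperedges and faces at once. For maps, this is the model of dually weighted graphs. Di Francesco and Itzykson wrote its character expansion \cite{DI}. Kazakov, Staudacher and Wynter derived planar saddle point equations and solved them for special weights \cite{KSW}, see also \cite{KL}. The general problem has remained out of reach of the usual methods (see the introduction of \cite{AB}).

The closest results in higher genus come from geometry. When cycle lengths are bounded, Rossi related these numbers to the Gromov--Witten theory of an orbifold line \cite{Ro}. At a semisimple point, \cite{Te,DOSS} then provide a recursion on formal discs, whose input is encoded in an $R$-matrix. This does not identify a curve, and it does not apply to unbounded cycle lengths. One-dimensional mirrors are known for orbifolds of positive Euler characteristic \cite{MT,BvG}, which is a severe restriction on the lengths as soon as $r\geq3$.

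\smallskip

We remove these restrictions. For any number of points and generic rational weights, we determine a curve by a closed system of equations (Theorem 1), and we prove that the recursion on this curve gives all genera (Theorem 2). Every Hurwitz number of the sphere is obtained in this way. We deduce that the generating functions are differentially algebraic, for all rational weights (Theorem 3).

Besides the general properties of the recursion, the proof uses one earlier theorem, which concerns the Plancherel measure and is recalled in section 3.1.

\bigskip
{\bf Outline of the article:}
\begin{itemize}
\item Section 2 defines the generating functions and the recursion.
\item Section 3 attaches a sphere to each factor of the character expansion, and derives the loop equations of the coupled spheres.
\item Section 4 determines the curve, its Bergman kernel and its Cauchy formula.
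\item Section 5 proves the residue formula and gives examples.
\item Section 6 reduces all genera to finitely many planar series.
\item Section 7 compares with the known case of two points.
\end{itemize}

\section{Definitions and notations}

\subsection{Definition of the model}

Fix $r\geq1$ and weights $t_{s,k}$, for $1\leq s\leq r$ and $k\geq1$. We define
\begin{equation}
F_g=\sum_{n\geq1}\frac{z^n}{n!}\sum_{\sigma_1,\dots,\sigma_r}\ \prod_{s=1}^r\ \prod_{c\ {\rm cycle\ of}\ \sigma_s}t_{s,|c|}.
\end{equation}
The permutations $\sigma_s$ of $n$ letters have product $1$, generate a transitive group, and have $(r-2)n+2-2g$ cycles in total. They describe a connected covering of genus $g$. For $r=3$ and $t_{1,k}=\delta_{k,2}$, one counts maps by vertex degrees and face degrees. We set
\begin{equation}
P_s(x)=\sum_{k\geq1}t_{s,k}x^k,\qquad \partial_{s,k}=\frac{\partial}{\partial t_{s,k}}.
\end{equation}

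We call the weights \emph{generic} if each $P_s$ is a rational function, $P_s(x)=x+O(x^2)$, $P_s(\infty)=\infty$, and the zeros of $P_s'$ are simple. This is assumed unless otherwise stated. No Hurwitz number is lost. Indeed, the coefficient of $z^n$ in $F_g$ is a polynomial in finitely many weights, and $F_g$ is invariant under
\begin{equation}\label{scale}
t_{s,k}\to c^kt_{s,k}\quad\hbox{(for one $s$)},\qquad z\to z/c .
\end{equation}

Let $S_\lambda$ be the Schur function, written in terms of the power sums $p_k$, and let $d_\lambda=S_\lambda(1/\hbar,0,0,\dots)$. The Frobenius formula reads
\begin{equation}\label{Z}
Z:=\exp\sum_{g\geq0}\hbar^{2g-2}F_g=\sum_\lambda z^{|\lambda|}d_\lambda^2\prod_{s=1}^rf_s(\lambda),\qquad f_s(\lambda)=\frac{S_\lambda(t_s/\hbar)}{d_\lambda}.
\end{equation}

\subsection{Correlation functions}

For $m\geq1$, the shifted power sums are
\begin{equation}
T_m(\lambda)=\hbar^{m+1}\Big(\sum_{i\geq1}\big[(\lambda_i-i+\tfrac12)^m-(-i+\tfrac12)^m\big]+(1-2^{-m})\zeta_R(-m)\Big),
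\end{equation}
where $\zeta_R$ is the Riemann zeta function. Inserting $T_m$ in (\ref{Z}) adds a point ramified by a completed $m$-cycle \cite{OP}. We shall see that the cumulants for the normalized measure (\ref{Z}) have an expansion
\begin{equation}
\langle T_{m_1}\cdots T_{m_n}\rangle_c=\sum_{g\geq0}\hbar^{2g-2+2n}\langle T_{m_1}\cdots T_{m_n}\rangle_g .
\end{equation}
Since $T_1=\hbar^2(|\lambda|-1/24)$, they contain the $F_g$'s:
\begin{equation}\label{T1}
\langle T_1^{\,n}\rangle_g=(z\partial_z)^nF_g-\tfrac1{24}\delta_{g,1}\delta_{n,1}.
\end{equation}

\subsection{The recursion and its loop equations}

A \emph{spectral curve} is a Riemann surface, not necessarily compact or connected, with the following data:
\begin{itemize}
\item A meromorphic function $h$ such that $dh$ has finitely many zeros, all simple. They are the \emph{branch points}. Near each of them, $q\mapsto\bar q$ is the involution preserving $h$.
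\item Near each branch point, a holomorphic form $\om_{0,1}=y\,dh$ with $dy\neq0$.
\item A symmetric bidifferential $B=\om_{0,2}$, whose only pole is a double pole on the diagonal with leading coefficient $1$.
\end{itemize}
For $J=\{p_1,\dots,p_n\}$ and $2g-1+n>0$, the recursion is
\begin{equation}\label{TR}
\om_{g,n+1}(p,J)=\sum_a\Res_{q\to a}K(p,q)\,{\cal R}_{g,n}(q;J),
\end{equation}
where $a$ runs over the branch points, and
\begin{align}
K(p,q)&=\frac{\int_{\bar q}^qB(p,\cdot)}{2(\om_{0,1}(q)-\om_{0,1}(\bar q))},\\
{\cal R}_{g,n}(q;J)&=\om_{g-1,n+2}(q,\bar q,J)+\sum_{\substack{g_1+g_2=g\\ I\sqcup I'=J}}^{{\rm no}\ \om_{0,1}}\om_{g_1,|I|+1}(q,I)\,\om_{g_2,|I'|+1}(\bar q,I').
\end{align}

We use a formal field $\phi$. By definition, $\E[\phi(p_1)\cdots\phi(p_n)]$ are the moments whose cumulants are $\sum_g\hbar^{2g-2+2n}\om_{g,n}$. It is known \cite{EO07,BEO,BS} that the forms (\ref{TR}) are symmetric, have poles only at the branch points, and satisfy the \emph{loop equations}:
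\begin{equation}\label{loop}
\frac{\E[(\phi(q)+\phi(\bar q))\,O]}{dh(q)}\quad{\rm and}\quad\frac{\E[\phi(q)\phi(\bar q)\,O]}{dh(q)^2}\quad\hbox{are holomorphic at }q=a.
\end{equation}
Here $O$ is any product of fields at points away from $a$, which we call spectators. In terms of cumulants, the second condition says that
\begin{equation}\label{loopc}
\om_{0,1}(q)\,\om_{g,n+1}(\bar q,J)+\om_{0,1}(\bar q)\,\om_{g,n+1}(q,J)+{\cal R}_{g,n}(q;J)
\end{equation}
is $dh^2$ times a holomorphic function. The form (\ref{loop}) has the advantage of being linear in $\E$. The words even and odd will refer to $q\mapsto\bar q$.

\section{Loop equations}

Write $z=\eps^2$. We introduce $r+1$ spheres, each with its standard kernel $B$ and a distinguished point called its \emph{node}:
\begin{equation}
\begin{array}{llll}
C_0:& h=\eps(v+1/v),& \om^0_{0,1}=-\log(\eps v)\,dh,&\hbox{node }v=\infty,\\[2pt]
C_s:& h=P_s(\xi),& \om^s_{0,1}=-\log\xi\,dh,&\hbox{node }\xi=0.
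\end{array}
\end{equation}
The recursion on each sphere separately gives the \emph{bare} forms $\om^s_{g,n}$ and a field $\phi_s$. The modes of these fields are
\begin{equation}\label{modes}
T_m=-\Res_{v\to\infty}h^m\phi_0,\qquad G_{s,m}=\frac1m\Res_{\xi\to0}h^{-m}\phi_s\qquad(m\geq1).
\end{equation}
The residues are applied to one variable of the cumulants at a time, and $\log h\,dh$ is first added to $\om_{0,1}^s$. For two modes in $\om^s_{0,2}$, one may subtract $dh\,dh'/(h-h')^2$ without changing the result, so the order of the residues is irrelevant. We collect the modes in
\begin{equation}\label{wg}
w(h)=\sum_{m\geq1}T_mh^{-m-1},\qquad \gamma_s(h)=\sum_{m\geq1}mG_{s,m}h^{m-1},\qquad \gamma=\sum_{s=1}^r\gamma_s .
\end{equation}

\subsection{The Plancherel factor}

The double use of the letter $T_m$ is justified by the following theorem. It was conjectured by Norbury and Scott \cite{NS}, who proved it in genus $0$ and $1$, and it was proved in general in \cite{DOSS}. We state it through the correspondence of \cite{OP}.

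\begin{quote}
\emph{The cumulants of the functions $T_m(\lambda)$ for the measure $e^{-z/\hbar^2}z^{|\lambda|}d_\lambda^2$ are the cumulants of the modes $T_m$ of $\phi_0$.}
\end{quote}

\subsection{The Schur factors}

Treat the $T_m$'s as indeterminates, and define
\begin{equation}
\Phi_s(T)=\E\exp\Big(\hbar^{-2}\sum_mG_{s,m}T_m\Big).
\end{equation}
We have $T_m(\lambda)=O(\hbar^{m+1})$, and the mode $G_{s,1}$ of $\om^s_{0,1}$ vanishes because $t_{s,1}=1$. Hence $\Phi_s(T(\lambda))\in1+\hbar\,\C[[\hbar]]$.

\stat{Lemma 1} For every partition $\lambda$,
\begin{equation}\label{leg}
\boxed{f_s(\lambda)=\frac{\Phi_s(T(\lambda))}{\Phi_s(T(\emptyset))}}
\end{equation}

This is related to the closed formulas of \cite{ABDKS} for curves with unramified $y$. Our proof is an exact version of the large $N$ computation of characters in \cite{KSW}.

\stat{Proof} We drop the index $s$, and we check the Murnaghan--Nakayama rule by the residue theorem. Let $k\neq0$ be an integer and $N\geq\ell(\lambda)+|k|$. Extend $S_\lambda$ to sequences of integers by the Jacobi--Trudi determinant. The rule is
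\begin{equation}\label{MN}
\sum_{i=1}^NS_{\lambda+ke_i}=\begin{cases}p_kS_\lambda&(k>0),\\ |k|\,\partial S_\lambda/\partial p_{|k|}&(k<0).\end{cases}
\end{equation}

Put $a_j=\hbar(\lambda_j-j+\frac12)$ and $h_\pm=h\pm k\hbar/2$. Consider the rational function
\begin{equation}
R_k(h)=\hbar^{-k}\,\frac{\Gamma(h_-/\hbar+N+\frac12)}{\Gamma(h_+/\hbar+N+\frac12)}\prod_{j=1}^N\frac{h_+-a_j}{h_--a_j}.
\end{equation}
For $k>0$, the poles of the ratio of Gamma functions are cancelled by the factors $h_+-a_j$ with $j>N-k$. So the only possible poles are at $h_-=a_i$. We have $d_\lambda=\hbar^{-|\lambda|}\prod_{i<j}(l_i-l_j)/\prod_il_i!$, where $l_i=\lambda_i+N-i$. Therefore the residue at $h_-=a_i$ is $k\hbar\,d_{\lambda+ke_i}/d_\lambda$. Moreover, Stirling's series gives the expansion at large $h$:
\begin{equation}\label{Rk}
R_k(h)=\exp\Big(\hbar^{-1}\int_{h_-}^{h_+}(w(c)-\log c)\,dc\Big),\qquad T=T(\lambda).
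\end{equation}

Replacing $\lambda$ by $\lambda+ke_i$ adds $\hbar(h_+^m-h_-^m)$ to $T_m$, where $h_-=a_i$. Thus
\begin{equation}\label{move}
\sum_i\frac{d_{\lambda+ke_i}\Phi(T(\lambda+ke_i))}{d_\lambda\,\Phi(T(\lambda))}=\frac1{k\hbar}\,[h^{-1}]\,V_k(h),
\end{equation}
with
\begin{equation}
V_k(h)=R_k(h)\,\frac{\Phi\big((T_m+\hbar h_+^m-\hbar h_-^m)_m\big)}{\Phi(T)}.
\end{equation}
By (\ref{Rk}), $V_k$ makes sense as a power series in $\hbar$ and the $T_m$'s, whose coefficients are Laurent series in $h$.

These Laurent series are expansions of rational functions of $\xi$. Indeed,
\begin{equation}\label{Vk}
V_k=\frac1{\Phi(T)}\,\E\Big[:\!\exp\Big(\hbar^{-1}\int_{h_-}^{h_+}\phi\Big)\!:\ \exp\Big(\hbar^{-2}\sum_mG_mT_m\Big)\Big].
\end{equation}
Here the integral is expanded by Taylor's formula at the point $\xi$. The colons mean that $dh\,dh'/(h-h')^2$ is subtracted from $\om_{0,2}$ when both its points are integration variables. To check (\ref{Vk}), expand near $\xi=0$. In every cumulant, $\phi$ becomes $(\gamma_s-\log h)dh$, with one exception. When $\om_{0,2}$ joins $\phi$ to a mode $G_m$, there is the additional term
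\begin{equation}\label{contact}
\frac1m\Res_{h'\to0}\frac{h'^{-m}\,dh'\,dh}{(h-h')^2}=h^{-m-1}dh.
\end{equation}
These terms produce $w$ in (\ref{Rk}).

It follows that $V_k=\xi^{-k}e^L$, where $L$ is a series without constant term whose coefficients are rational. They are linear combinations of $\partial_h^j\log\xi$ with $j\geq2$, and of $h$-derivatives on the diagonal of the other bare forms, divided by $dh$ in each variable.

Let $k>0$, and consider the residues of $(V_k-\xi^{-k})dh$ away from $\xi=0$.

$\bullet$ At a branch point, $V_k(q)+V_k(\bar q)$ is holomorphic, by the higher loop equations of Appendix A. The residue vanishes.

$\bullet$ At a pole of $h$, choose a local coordinate with $h=\kappa^{-e}$. A holomorphic form divided by $dh$ is $O(\kappa^{e+1})$. Both $\partial_h^2\log\xi$ and the regularized $\om_{0,2}/dh^2$ are $O(h^{-2})$, hence $O(\kappa^{e+1})$. So $L=O(\kappa^{e+1})$, and the form is holomorphic. This includes $\xi=\infty$.

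There is no other pole, and therefore
\begin{equation}\label{tk}
[h^{-1}]V_k=\Res_{\xi\to0}\xi^{-k}dP=k\,t_k\qquad(k>0).
\end{equation}
By (\ref{MN}) and (\ref{move}), the linear form ${\cal L}(S_\lambda)=d_\lambda\Phi(T(\lambda))$ satisfies ${\cal L}(p_kS_\lambda)=(t_k/\hbar)\,{\cal L}(S_\lambda)$. It is thus ${\cal L}(1)$ times the evaluation at $p_k=t_k/\hbar$. \fin

With the lemma proved, the second line of (\ref{MN}) gives, at $T=T(\lambda)$,
\begin{equation}\label{dk}
[h^{-1}]V_{-k}=-k^2\hbar^2\,\partial_{s,k}\log f_s(\lambda)\qquad(k>0).
\end{equation}

\subsection{The coupled spheres}

Take the fields $\phi_0,\dots,\phi_r$ independent, and define
\begin{equation}\label{couple}
\langle O\rangle=\frac{\E[O\,e^{\cal I}]}{\E[e^{\cal I}]},\qquad {\cal I}=\hbar^{-2}\sum_{s=1}^r\sum_{m\geq1}G_{s,m}T_m .
\end{equation}
Averaging over $\phi_1,\dots,\phi_r$ produces $\prod_s\Phi_s(T)$. By sections 3.1 and 3.2, the expectation (\ref{couple}) of a polynomial in the $T_m$'s is its expectation for the measure (\ref{Z}).

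Let $\beta=(\beta_0,\dots,\beta_r)$ be a Laurent series in $\eps$ whose coefficients are rational 1-forms on $C_0\sqcup\dots\sqcup C_r$. We say that $\beta$ is \emph{matched} if its expansions at the nodes are
\begin{equation}\label{match}
\beta_s=(w^\beta+\gamma_s^\beta)\,dh\quad(s\geq1),\qquad \beta_0=(w^\beta+\gamma^\beta)\,dh .
\end{equation}
Here the series have the shape (\ref{wg}), with coefficients $T_m(\beta)=O(\eps^{m-c})$ and $G_{s,m}(\beta)=O(\eps^{-c})$ for some constant $c$. Up to a monomial, these expansions lie in $\C[[h,\eps/h]]$. An identity in that ring can be read near $\xi=0$ as well as near $v=\infty$. When both sides have rational coefficients, it then holds on the whole sphere.

\stat{Lemma 2} The cumulants of the fields for (\ref{couple}) have the form $\sum_{g\geq0}\hbar^{2g-2+2n}\om_{g,n}$, where $\om_{g,n}$ is a Laurent series in $\eps$. Order by order in $\eps$:
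\begin{enumerate}
\item Apart from the bare $\om_{0,1}^s$ and $\om_{0,2}^s$, these forms are rational, with poles only at the nodes and at the branch points.
\item They are matched in each variable, after adding $\log h\,dh$ to $\om_{0,1}$. The coefficients in (\ref{match}) are the cumulants with the corresponding mode inserted.
\item They satisfy the loop equations at every branch point.
\end{enumerate}
Moreover $\om_{0,1}/dh$ differs from its bare value by $O(\eps)$.

\stat{Proof} A cumulant is a sum over connected graphs, in the manner of \cite{BS}. The vertices are bare cumulants. Each edge joins a mode $T_m$ to a mode $G_{s,m}$, and carries $\hbar^{-2}$. The total power of $\hbar$ is $2g-2+2n$, where $g$ is the number of loops plus the sum of the genera of the vertices.

Let us count the total degree in $(\hbar,\eps)$. Since $\om^0_{g,n}$ is proportional to $\eps^{2-2g-n}$, a vertex on $C_0$ contributes $1$ for each point and $m+1$ for each mode $T_m$. A vertex $\om^s_{g,k}$ with $s\geq1$ contributes $2g-2+2k$. This is at least $k$, except for $\om^s_{0,1}$, which can only carry a mode with $m\geq2$. Hence the degree is at least the number of edges, and at least $\sum_{\rm edges}(m-1)$. Only finitely many graphs contribute to each order. This gives the expansion, property 1, the last assertion, and the orders in $\eps$ required in (\ref{match}).

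Expand in a point near the node of $C_s$. This inserts $(\gamma_s-\log h)dh$, except for the additional term (\ref{contact}), which inserts $w\,dh$ at the other end of an edge. On $C_0$ the expansion inserts $(w-\log h)dh$, and the additional term is
$$-\Res_{h'\to\infty}\frac{h'^m\,dh'\,dh}{(h-h')^2}=mh^{m-1}dh.$$
It inserts $\gamma\,dh$. This proves property 2.

Finally, the modes in $e^{\cal I}$ are residues at the nodes, so they are spectators in (\ref{loop}). Property 3 follows by linearity. \fin

From now on, $\om_{g,n}$ and $B=\om_{0,2}$ denote the coupled forms. Cumulants with no point on $C_0$ are power series in $z$, by section 3.1.

\section{Leading order and algebraic geometry}

\subsection{Behavior at the branch points}

Near a branch point, call a series in $\eps$ \emph{regular} if its coefficients are holomorphic functions of $h$ (of $h/\eps$ on $C_0$). Put $y=\om_{0,1}/dh$. By the loop equations, $y(q)+y(\bar q)$ and $(y(q)-y(\bar q))^2$ are regular. The latter has a simple zero at $\eps=0$. By the Weierstrass preparation theorem, there is a series $u_a$ such that
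\begin{equation}\label{loc1}
y(q)-y(\bar q)=\zeta\times(\hbox{regular and invertible}),\qquad \zeta=\sqrt{h-u_a}.
\end{equation}
On $C_0$ we adjoin $\eps^{1/2}$ to write this. The loop equations with one spectator say that the even part of $B(p,q)/dh(q)$ is regular, and that its odd part times (\ref{loc1}) is regular. Hence
\begin{equation}\label{loc2}
B(p,q)=(\hbox{regular})\,dh+(\hbox{regular})\,d\zeta .
\end{equation}
So $y$ and $B(p,\cdot)$ are holomorphic in $\zeta$, and $dy/d\zeta\neq0$. The poles seen order by order in $\eps$ only reflect the displacement of the critical value to $u_a$.

\subsection{The master loop equation}

Define
\begin{equation}\label{H}
H_s(x)=P_s(x)+\sum_{k\geq1}k\,\partial_{s,k}F_0\;x^{-k}.
\end{equation}
Let $x_s(h)\in\C((h))[[z]]$ be its inverse series, which reduces to $P_s^{-1}(h)$ at $z=0$.

\stat{Theorem 1} Let the weights be arbitrary, with $t_{s,1}\neq0$. There is a series $X\in h+h^{-1}\C[h^{-1}][[z]]$ such that
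\begin{equation}\label{master}
\boxed{\ \frac X{x_1},\ \dots,\ \frac X{x_r}\quad{\rm and}\quad X+\frac{z\,X^{r-1}}{x_1\cdots x_r}\quad\hbox{contain no negative power of }h.\ }
\end{equation}
These conditions determine $X$, and they determine each $H_s$ among the elements of $P_s+zx^{-1}\C[x^{-1}][[z]]$.

\stat{Proof} \emph{Uniqueness.} At $z=0$ the last condition gives $X=h$. Suppose that two solutions agree below order $z^j$, and let $\delta X,\delta H_s$ be their differences at that order. The last condition gives $\delta X=0$. The condition on $X/x_s$ then says that $P_s(x)\,\delta H_s(x)/(x^2P_s'(x))$ has no pole at $x=0$. Hence $\delta H_s=0$.

\emph{Existence.} Each coefficient of (\ref{master}) is an algebraic identity in finitely many weights, compatible with (\ref{scale}). So we may take generic weights. In this proof and the next, $w$ and $\gamma_s$ stand for their genus zero expectations. Set
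\begin{equation}\label{xs}
X=he^{-w},\qquad x_s=he^{-w-\gamma_s}.
\end{equation}

We first check that $x_s$ is the inverse of (\ref{H}). Average (\ref{tk}) and (\ref{dk}) over $\lambda$. As $\hbar\to0$, the average of $V_k$ tends to $x_s^{-k}$. Therefore
$$\Res x_s^{-k}dh=k\,t_{s,k},\qquad \Res x_s^{k}\,dh=-k^2\partial_{s,k}F_0 .$$
We also have $\Res h\,dx_s/x_s=[h^{-1}]w=0$. These residues give all the coefficients of $h$ as a series in $x_s$, and so $h=H_s(x_s)$.

The ratio $X/x_s=e^{\gamma_s}$ has no negative power. For the last condition we work on $C_0$, where $\bar v=1/v$. By Lemma 2, the form $\om_{0,1}-\om^0_{0,1}$ has poles only at $v=\pm1,\infty$, and its polar part at $\infty$ is $\gamma\,dh$. Its even part is regular at $\pm1$. Thus
\begin{equation}\label{even}
y(v)+y(1/v)=\gamma-\log z .
\end{equation}
Since $X=e^{\gamma-y}$, we get $X(1/v)=ze^\gamma/X(v)=zX^{r-1}/(x_1\cdots x_r)$. At each order in $\eps$, the sum $X(v)+X(1/v)$ is a rational function of $h/\eps$. It is regular at the branch points by section 4.1. So it is a polynomial, which is the last condition. \fin

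\subsection{The Bergman kernel}

On $C_s$, the series $x_s=e^{-y}=\xi+O(z)$ has rational coefficients. We use it as a formal coordinate $x$, in which $h=H_s(x)$.

\stat{Lemma 3} On $C_s\times C_{s'}$, for $s,s'\geq1$,
\begin{equation}\label{B}
\boxed{\ B=\frac{\delta_{s,s'}\,dx\,dx'}{(x-x')^2}+\sum_{k,l\geq1}kl\;\partial_{s,k}\partial_{s',l}F_0\;\frac{dx\,dx'}{x^{k+1}x'^{\,l+1}}\ }
\end{equation}

\stat{Proof} By section 4.1, $x$ and $\zeta$ are holomorphic functions of each other at a branch point. So $B$, written in the coordinates $x,x'$, has no pole there. Its only poles are on the diagonal and at $x=0$ or $x'=0$. Hence it has the shape (\ref{B}), with coefficients to be identified.

Let $\beta$ be the coefficient of $x^{-k-1}dx$ in $B(p,\cdot)$, as $p$ tends to $x=\infty$ on $C_s$. It is a matched form. Define
$$\delta X=-Xw^\beta,\qquad \delta x_{s'}=-x_{s'}(w^\beta+\gamma^\beta_{s'}).$$
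The corresponding variation of $H_{s'}$ satisfies $\delta H_{s'}\,dx'/x'=\beta_{s'}$. In particular $\delta P_{s'}=k\,\delta_{s,s'}x'^k$.

This variation solves the linearization of (\ref{master}). For $X/x_{s'}$ this is clear. For the last condition, write $\bar X=ze^\gamma/X$. Then
$$\delta(X+\bar X)=-(X-\bar X)(w^\beta+\tfrac12\gamma^\beta)+\tfrac12(X+\bar X)\gamma^\beta .$$
As in (\ref{even}), the even part of $\beta_0$ is $\frac12\gamma^\beta dh$. So $w^\beta+\frac12\gamma^\beta$ is the odd part of $\beta_0/dh$. By (\ref{loc1}) and (\ref{loc2}), its product with $X-\bar X$ is even and regular, hence polynomial in $h$ at each order.

The derivative $k\partial_{s,k}$ of the solution of Theorem 1 solves the same linear system, with the same $\delta P_{s'}$. The uniqueness argument of Theorem 1 applies to this system, so $\delta H_{s'}=k\partial_{s,k}H_{s'}$. This is (\ref{B}). \fin

Thus $H_s$ and $B$ are both determined by (\ref{master}), without any prior knowledge of Hurwitz numbers.

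\subsection{The Cauchy formula}

The matching condition plays the role that the vanishing of $\cal A$-periods plays in \cite{EO05}.

\stat{Lemma 4} Let $\beta$ be matched, with poles only at the nodes and at the branch points. Assume that the even part of $\beta/dh$ is regular at each branch point. Then
\begin{equation}\label{cauchy}
\beta(p)=\sum_a\Res_{q\to a}\Big(\int^qB(p,\cdot)\Big)\beta(q).
\end{equation}

\stat{Proof} The form $\alpha=B(p,\cdot)$ is matched. Neither $\alpha$ nor $\beta$ has a residue at a node, by (\ref{match}), or at a branch point, since their even parts are regular. So $\alpha$ has a rational primitive on each sphere, and the constants of integration are irrelevant.

The residues of $(\int\alpha)\beta$ on all the spheres add up to zero. The residue at $p$ is $-\beta(p)$. The residue at the node of $C_s$, $s\geq1$, is
$$\sum_{m\geq1}\big(G_{s,m}(\alpha)\,T_m(\beta)-T_m(\alpha)\,G_{s,m}(\beta)\big).$$
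By (\ref{match}), the residue at the node of $C_0$ is minus the sum of these expressions over $s$. The nodes cancel, and (\ref{cauchy}) remains. \fin

\section{Solution by residues}

\subsection{Solution for any genus}

The series (\ref{H}) and (\ref{B}) converge for small $z$. Indeed, a planar covering of degree $n$ is encoded by a planar map with $rn$ edges, there are exponentially many such maps \cite{Tu}, and $t_{s,k}$ grows at most exponentially. So for some constant $c$,
$$|\partial_{s,k}F_0|\leq(c|z|)^k,\qquad|\partial_{s,k}\partial_{s',l}F_0|\leq(c|z|)^{\max(k,l)}.$$
When $s=s'$, the last exponent can be replaced by $k+l$.

Fix $0<\rho<1$ such that no $P_s$ has a pole or a critical point in $|x|\leq\rho$. For small $z\neq0$, let $\Sigma$ be the disjoint union of the following domains of the Riemann sphere:
\begin{equation}
\Sigma_1=\{|x|>|\eps|/2\},\qquad \Sigma_s=\{|x|>\rho\}\quad(2\leq s\leq r).
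\end{equation}
We make it a spectral curve by setting
\begin{equation}\label{curve}
h=H_s(x)\ \hbox{ on }\Sigma_s,\qquad \om_{0,1}=-\log x\,dh,\qquad B\ \hbox{ as in (\ref{B})}.
\end{equation}
There is one branch point near each zero of each $P_s'$. Since $\partial_{1,1}F_0=z+O(z^2)$, there are exactly two more, at $x=\pm\eps+O(\eps^2)$ on $\Sigma_1$. All of them are simple.

\stat{Theorem 2} Let $r\geq1$, let the weights be generic, and let $z\neq0$ be small. Let $W_{g,n}$ be the forms produced by the recursion (\ref{TR}) on the curve (\ref{curve}). For $n\geq1$ and $2g-2+n>0$, the series $\langle T_{m_1}\cdots T_{m_n}\rangle_g$ converges, and
\begin{equation}\label{main}
\boxed{\ \langle T_{m_1}\cdots T_{m_n}\rangle_g=\frac1{(2\pi i)^n}\oint\cdots\oint\ \prod_{j=1}^nH_1(x_j)^{m_j}\ W_{g,n}(x_1,\dots,x_n)\ }
\end{equation}
where the contours are the circle $|x|=\rho$ of $\Sigma_1$. In particular, for all $g\geq1$,
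\begin{equation}\label{mainF}
\boxed{\ z\,\frac{\partial F_g}{\partial z}=\frac{\delta_{g,1}}{24}+\frac1{2\pi i}\oint H_1(x)\,W_{g,1}(x)\ }
\end{equation}

\stat{Proof} We proceed in three steps.

\smallskip
\emph{The coupled forms satisfy the recursion.} Let $\beta=\om_{g,n+1}(\cdot,J)$, with $2g-1+n>0$. By Lemma 2, it satisfies (\ref{cauchy}). The product of the two even parts is regular, and an odd form has no residue. So only the odd parts contribute:
$$\beta(p)=\sum_a\Res_{q\to a}K(p,q)\,\big(\om_{0,1}(q)-\om_{0,1}(\bar q)\big)\,\frac{\beta(q)-\beta(\bar q)}2 .$$
By (\ref{loopc}) and the linear loop equation, the factor multiplying $K$ is ${\cal R}_{g,n}$ plus a regular multiple of $dh^2$. By (\ref{loc1}) and (\ref{loc2}), $K$ is a regular multiple of $1/dh$. The unknown regular term therefore has no residue, and we obtain (\ref{TR}) order by order in $\eps$.

\smallskip
\emph{The sphere $C_0$ is a part of $\Sigma_1$.} Replace $\phi_0$ by
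$$\phi_0'=\phi_0-(\gamma_2+\dots+\gamma_r)\,dh,$$
where the $\gamma_s$ are the fields (\ref{wg}). At each order in $\eps$, the subtracted term is a polynomial in $h$ times $dh$.

The recursion remains true after this change. In the external variables $p,J$, this follows by linearity, since the modes $G_{s,m}$ are residues on $C_s$. In the variables $q,\bar q$, the kernel $K$ is unchanged because it involves only odd parts. By the linear loop equation, ${\cal R}_{g,n}$ changes by a regular multiple of $dh^2$.

By Lemma 2, $\phi_0'$ and $\phi_1$ have the same expansion $(w+\gamma_1-\log h)dh$ at their nodes. This also holds in both variables of $B$, once $dh\,dh'/(h-h')^2$ is subtracted. So we may use $x=x_1=\eps(v+O(\eps))$ as a formal coordinate on $C_0$. The identities $h=H_1(x)$, $\om_{0,1}=-\log x\,dh$ and (\ref{B}) with $s=1$ then hold on $C_0$.

\smallskip
\emph{The two recursions coincide.} In the recursion on $\Sigma$, write the residues as integrals over fixed small circles. These are drawn in the variable $x$ around the zeros of $P_s'$, and in the variable $x/\eps$ around $\pm1$. On them, $h$, the involution, $K$ and $B$ are convergent Laurent series in $\eps$. By section 4 and the previous step, these series are the formal data on $C_s$ and on $C_0$ respectively.

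Residues are invariant under the formal changes of coordinate $\xi\to x$ and $v\to x/\eps$. By induction on $2g+n$, the Laurent expansion of $W_{g,n}$ in $\eps$ is therefore $\om_{g,n}$. Finally, integrating $h^m\om_{g,n}/2\pi i$ over $|x|=\rho$ takes the residue at the node of $C_1$. By (\ref{match}), this inserts $T_m$. We get (\ref{main}), and (\ref{mainF}) follows from (\ref{T1}). \fin

Iterating the recursion writes $W_{g,n}$ as a sum over the cubic graphs of \cite{Ey04,EO07}, with $n$ legs and $g$ loops. Each vertex sits at a branch point of some $\Sigma_s$, and the kernel (\ref{B}) propagates between different components.

\subsection{Examples}

$\bullet$ \emph{The curve to second order.} Let $e_1,e_2$ be the elementary symmetric functions of $t_{1,2},\dots,t_{r,2}$. The system (\ref{master}) gives
$$X=h-\frac{z+e_2z^2}h-\frac{e_1z^2}{h^2}-\frac{z^2}{h^3}+O(z^3).$$
Hence $z\partial_zF_0=z+e_2z^2+O(z^3)$. The second term counts double coverings ramified over two of the $r$ points.

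\medskip
$\bullet$ \emph{A check of Lemma 1.} For $P=x+tx^2$, the recursion gives $\om^s_{1,1}/dh=-t^2/3$ at $\xi=0$, and
$$\log\Phi=\hbar^{-2}\Big(\frac t2T_2-\frac{t^2}2T_3+\frac{t^2}2T_1^2\Big)-\frac{t^2}3T_1+O(t^3).$$
In terms of the contents $c$ of the boxes of $\lambda$, formula (\ref{leg}) becomes
$$\log f(\lambda)=\hbar t\sum c+\hbar^2t^2\Big(\binom{|\lambda|}2-\frac32\sum c^2\Big)+O(t^3).$$
This agrees with the central characters of one and of two disjoint transpositions.

\medskip
$\bullet$ \emph{Genus one.} Number the branch points $a_1,\dots,a_N$, and write $h=u_i+\zeta^2$ near $a_i$. Define local data by
\begin{equation}\label{data}
\begin{array}{rcl}
\om_{0,1}^{\rm odd}&=&(\psi_i\zeta+\tilde\psi_i\zeta^3+\cdots)\,dh,\\[3pt]
B(p,\cdot)^{\rm odd}&=&\sum_{k\geq0}\beta_{i,k}(p)\,\zeta^{2k}d\zeta,\\[3pt]
B&=&\big(\delta_{i,j}(\zeta-\zeta')^{-2}+b_{ij}+\cdots\big)\,d\zeta\,d\zeta'\quad\hbox{near }(a_i,a_j),
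\end{array}
\end{equation}
and $\theta_{i,k}=T_1(\beta_{i,k})=\frac1{2\pi i}\oint H_1\beta_{i,k}$. The single graph of genus one gives
\begin{equation}\label{F1}
z\frac{\partial F_1}{\partial z}=\frac1{24}-\sum_{i=1}^N\Big[\Big(\frac{b_{ii}}{4\psi_i}-\frac{\tilde\psi_i}{16\psi_i^2}\Big)\theta_{i,0}+\frac{\theta_{i,1}}{48\psi_i}\Big].
\end{equation}

\section{Reduction to finitely many planar series}

The recursion involves more and more Taylor coefficients as $g$ grows. We show that finitely many of them determine the others. The mechanism is a Fuchsian system, as in the theory of Frobenius manifolds \cite{Du}.

\stat{Theorem 3}
\begin{enumerate}
\item Let the weights be generic, and let the finite critical values of $P_1,\dots,P_r$ be non-zero and pairwise distinct. For $n\geq1$ and $2g-2+n>0$, the series $(z\partial_z)^nF_g$ is a rational function of the $M=N(N+5)/2$ quantities $u_i,\psi_i,\theta_{i,0}$ and $b_{ij}$ $(i<j)$. This function has rational coefficients and depends only on $g,n,N$.
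\item Let $P_1,\dots,P_r$ be any rational functions of degree at most $d$ vanishing at $0$. Put $N=2+2rd$. For every $g$, there is a non-zero polynomial relation with rational coefficients between the series $(z\partial_z)^nF_g$, $3\leq n\leq M+3$.
\end{enumerate}

\stat{Proof} Let $\cal V$ be the space of forms which satisfy the hypotheses of Lemma 4 and have poles of finite order in $\zeta$ at the branch points. By (\ref{cauchy}), an element of $\cal V$ is determined by its principal parts there. The form $\beta_{i,k}$ is the element whose only principal part is $(2k+1)\zeta^{-2k-2}d\zeta$ at $a_i$.

The space $\cal V$ is stable under $D:\beta\mapsto d(\beta/dh)$ and under $\beta\mapsto d(h\beta/dh)$. Indeed these operations preserve (\ref{match}) and parity, and they create no pole at the poles of $h$.

Put $\varphi_i=\beta_{i,0}/dh$. Computing the principal parts of $d((h-u_i)\varphi_i)\in\cal V$, we find
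\begin{equation}\label{fuchs}
(h-u_i)\,\partial_h\varphi_i=-\frac32\varphi_i+\frac12\sum_l(u_i-u_l)\,b_{il}\,\varphi_l .
\end{equation}
Write the odd part of $\varphi_i$ at $a_j$ as $\sum_{k\geq-1}c_{i,k}\zeta^{2k-1}$, so that $c_{i,-1}=\delta_{i,j}/2$. Then (\ref{fuchs}) reads
$$(u_j-u_i)(k+\tfrac12)\,c_{i,k+1}+(k+1)\,c_{i,k}=\frac12\sum_l(u_i-u_l)\,b_{il}\,c_{l,k}.$$
The $u_i$'s are distinct and non-zero, the two small ones being $\pm2\eps+O(\eps^2)$. The equations with $i\neq j$ give $c_{i,k+1}$, and the next equation with $i=j$ gives $c_{j,k+1}$. So all these coefficients lie in the field $\mathbb K$ generated over $\mathbb Q$ by the $M$ quantities.

The forms $D^k\beta_{i,0}$ have triangular principal parts. Hence each $\beta_{i,k}$ is a $\mathbb K$-linear combination of them, and its odd Laurent coefficients lie in $\mathbb K$. Since $T_1(D\beta)=0$, we also have $\theta_{i,k}\in\mathbb K$.

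Similarly $d(h\,\partial_hy)\in\cal V$, because the logarithms disappear from it. Its principal parts give
$$\partial_h(h\,\partial_hy)=-\frac12\sum_lu_l\psi_l\,\varphi_l .$$
As $u_j\neq0$, the odd Taylor coefficients of $y$ at $a_j$ lie in $\mathbb K$.

Only odd parts contribute to the residues (\ref{TR}), apart from the universal singular part of $B(q,\bar q)$. By induction, $\om_{g,n}$ is a $\mathbb K$-linear combination of products of $\beta_{i,k}$'s, given by formulas depending only on $g,n,N$. With (\ref{T1}), this proves part 1.

Any $M+1$ rational functions of $M$ variables are algebraically dependent. This gives a relation as in part 2, which depends only on $g$ and $N$. It is unaffected by the scaling (\ref{scale}). So it holds when the $P_s$ are general rational functions of degree $d+1$ fixing $0$ and $\infty$, for which $N=2+2rd$. The functions of part 2 are coefficientwise limits of these. The coefficients of $F_g$ are polynomials in the weights, so the relation passes to the limit. \fin

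For instance, take two sets of integers which are finite or ultimately periodic. The generating function of genus $g$ maps with vertex degrees in the first set and face degrees in the second is differentially algebraic.

\section{The case of two points}

For $r=2$ all coverings are cyclic, so $F_0=\sum_kz^kt_{1,k}t_{2,k}/k$ and $F_g=0$ for $g\geq1$. We get
$$H_1(x)=P_1(x)+P_2(z/x),\qquad H_2(x)=H_1(z/x).$$
On $\Sigma_1\times\Sigma_2$, the kernel is $z\,dx\,dx'/(xx'-z)^2$. Embed $\Sigma_2$ in the sphere of $\Sigma_1$ by $x\mapsto z/x$, and change the sign of the field on $\Sigma_2$. The kernel becomes $dx\,dx'/(x-x')^2$ everywhere. The curve is then a single sphere. For polynomial weights, it is the Laurent polynomial mirror of the line with two orbifold points \cite{MT}.

For $P_1=P_2=x$ and $z=1$, the branch point $x=1$ has
$$\psi=-1,\qquad\tilde\psi=\tfrac1{24},\qquad b=-\tfrac18,\qquad\theta_0=1,\qquad\theta_1=\tfrac38 .$$
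It contributes $1/48$ to the sum in (\ref{F1}), and so does $x=-1$. We recover $F_1=0$.

\section{Conclusion}

The residue method of \cite{EO05} does not need an algebraic curve. It needs loop equations near the branch points and a bilinear identity. Both survive when several spheres are coupled at one node, and this gives the Hurwitz numbers of the sphere with any number of profiles, in every genus.

We have characterized the curve by the system (\ref{master}), and we do not have a closed form for it in general. For non-generic weights, the numbers are obtained by specializing the generic ones, and it would be useful to have a recursion written directly on the degenerate curve. Another question is whether Lemma 1 extends to Jack polynomials, which would give access to non-orientable coverings.

\appendix
\section{Higher loop equations}

The following statement is due to \cite{DKPS,ABDKS}. We include a short proof, based on the second order equation for a degenerate field \cite{BPZ}.

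\stat{Lemma} Assume (\ref{loop}) at the branch point $a$. Let ${\cal W}(q)=\;:\!\exp(\hbar^{-1}\int_{h_-}^{h_+}\phi)\!:$, where $h_\pm=h(q)\pm k\hbar/2$ and the integral is taken near $q$. For all spectators $O$, the expression $\E[({\cal W}(q)+{\cal W}(\bar q))\,O]$ is holomorphic at $a$, at each order in $\hbar$.

\stat{Proof} All identities below are meant inside $\E[\,\cdot\;O]$. Write $\phi/dh=e\pm o$ on the two sheets, as functions of a value $c$ of $h$. The covariances of $e$ with itself and of $o$ with itself have the singular part $\hbar^2/(2(c-c')^2)$. Colons subtract it. The covariance of $e$ with $o$ has no singularity on the diagonal.

By the linear loop equation, a factor $e(c)$ inside colons equals its Cauchy integral over a fixed circle around $h(a)$. So it can be treated as a spectator which depends holomorphically on $c$. The quadratic loop equation then says that $:\!o(c)^2\!:$ is holomorphic at $h(a)$.

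Consider
$$U=\;:\!\cosh\Big(\hbar^{-1}\int_{c_2}^{c_1}o\Big)\!:\;=\sum_{n\geq0}U_n(c_2)\,(c_1-c_2)^n,\qquad U_0=1,\quad U_1=0.$$
At each order in $\hbar$, the expression in the lemma is an entire function of $k$. Its Taylor coefficients are finite sums of products of one $U_n$, or a derivative of it, with derivatives of $e$. So it suffices to prove that each $U_n$ is holomorphic at $h(a)$, for all spectators.

Let $\tilde U$ be the same expression with $\sinh$, and let $\eta=(c-c_1)^{-1}-(c-c_2)^{-1}$. Wick's formula gives
$$:\!o(c)^2\!:\,U=\;:\!o(c)^2U\!:+\,\hbar\,\eta:\!o(c)\tilde U\!:+\,\tfrac14\hbar^2\eta^2\,U .$$
As a function of $c$, the left side is single valued and holomorphic at $h(a)$, since $U$ is a spectator for it. Let $Q(c)$ be its Cauchy integral over a fixed circle enclosing $h(a)$, $c_2$ and $c$. It is obtained by removing the principal parts at $c_1$ and $c_2$.

We have $:\!o(c_1)\tilde U\!:\;=\hbar\,\partial_{c_1}U$ and $:\!o(c_2)\tilde U\!:\;=-\hbar\,\partial_{c_2}U$. Evaluating $Q$ at $c=c_1$, we obtain
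$$\partial_{c_1}^2U-\frac{(\partial_{c_1}+\partial_{c_2})U}{c_1-c_2}=\frac{Q(c_1)}{\hbar^2}=\frac1{2\pi i\,\hbar^2}\oint\frac{:\!o(c)^2\!:\,U}{c-c_1}\,dc .$$
The coefficient of $(c_1-c_2)^{n-2}$ on the left is $n(n-1)U_n-U_{n-1}'$. On the right it involves only $U_0,\dots,U_{n-2}$, with additional spectators on the circle. The claim follows by induction on $n$. \fin

\end{document}
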